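\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{{\sc Theorem}}[section]
\newtheorem{lem}[thm]{{\sc Lemma}}
\newtheorem{prop}[thm]{{\sc Proposition}}
\newtheorem{cor}[thm]{{\sc Corollary}}
\newtheorem{defn}[thm]{{\sc Definition}}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\UU}{{\mathfrak U}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ph}{\varphi}
\newcommand{\bL}{\bar{\Lambda}}
\newcommand{\para}[1]{\par\medskip\noindent(#1)}
\newcommand{\head}[1]{\par\medskip\noindent{\scshape #1.\quad}}

\title[Fujiki relation in positive characteristic]
{Fujiki relation on symplectic varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Fujiki relation for projective symplectic varieties in every
positive characteristic, under a condition on Frobenius in degree two.
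The varieties may be singular or supersingular, and no lifting to
characteristic zero is assumed. We deduce a lifting theorem and
restrictions on fibre spaces. We also show that the hypotheses used over
the complex numbers do not suffice in characteristic two.
\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$. Put
$W=W(k)$, $W_m=W/p^m$ and $K=W[1/p]$, and let $\sigma$ be the Frobenius
of $W$.

\begin{defn}
A normal projective variety $Z$ over $k$ is symplectic if its smooth
locus $U$ carries a nondegenerate $2$-form $\omega$.
\end{defn}

\noindent
Over $\CC$ one also asks that $\omega$ extend to a resolution, and one
calls $Z$ \emph{primitive} if $H^1(Z,\OO_Z)=0$ and $\omega$ spans
$H^0(U,\Omega^2)$. The top intersection form on $H^2$ is then a multiple
of a power of a quadratic form of index $(3,b_2-3)$. This is due to
Fujiki \cite{Fu} for manifolds and to Matsushita \cite[Theorem 1.2]{Ma}
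for $\QQ$-factorial terminal varieties. The restrictions on the
singularities and the projectivity were removed by Kirschner \cite{Ki},
Schwald \cite[Theorem 2]{Sc} and Bakker--Lehn \cite{BL}. In
characteristic $p$, the quadratic form has been obtained for smooth
varieties of the known deformation types, by transport from
characteristic zero or along families \cite{Ya,FHL,Zo}. We prove the
relation without reference to a deformation type.

Let $H^*(Z)$ denote rigid cohomology, which is
$H^*_{\rm cris}(Z/W)\otimes K$ if $Z$ is smooth. Put
$M=H^2_{\rm cris}(U/W)$, and let $\Lambda_Z\subset M$ consist of the
classes whose image in $M\otimes K$ comes from $H^2(Z)$. A bar denotes
the quotient by torsion. Frobenius $\ph$ and $V=p^2\ph^{-1}$ act on
$\bL_Z$. We write $\dim Z=2n$, fix an ample line bundle $L$, and put
$$
 q_Z(\alpha)=(2n-1)\frac{\alpha^2L^{2n-2}}{L^{2n}}
 -(2n-2)\left(\frac{\alpha L^{2n-1}}{L^{2n}}\right)^2 .
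$$

\begin{thm}\label{main}
Let $Z$ be a symplectic variety over $k$ with the following properties.
\begin{enumerate}
\item $Z$ is Cohen--Macaulay and $Z\setminus U$ has codimension at least four.
\item $\dim H^0(U,\Omega^2)=1$ and $\dim H^2(Z,\OO_Z)=1$.
\item Neither $\ph$ nor $V$ is divisible by $p$ on $\bL_Z$.
\end{enumerate}
Then every $\alpha\in H^2(Z)$, and in particular every Cartier divisor,
satisfies
\begin{equation}\label{fujiki}
 \alpha^{2n}=L^{2n}\cdot q_Z(\alpha)^n .\tag{F}
\end{equation}
If $Z$ is smooth, then $q_Z$ is nondegenerate and $\chi(D)$ is a
polynomial in $q_Z(D)$ for divisors $D$. If $Z$ is smooth and $p$ is odd,
the hypothesis on $H^2(Z,\OO_Z)$ can be omitted.
\end{thm}

\head{Remark 1}
Condition (3) holds if $\bL_Z$ has a slope $<1$ and a slope $>1$, but it
is much weaker than this. If $Z$ is smooth, it fails only for the crystal
$\bar M\cong W(-1)^{b_2}$; see (2.2). For example, it holds for smooth $Z$
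with $b_2=h^{2,0}+h^{1,1}+h^{0,2}$ and $h^{0,2}\ne0$, supersingular or
not. In that case $\ph$ modulo $p$ is the nonzero map
$H^2_{\rm dR}\twoheadrightarrow H^2(\OO)\hookrightarrow H^2_{\rm dR}$.

\medskip
Call $Z$ \emph{superspecial} if $\ph$ and $V$ have the same kernel on
$\bL_Z/p\bL_Z$. For K3 surfaces this is the case of Artin invariant one.

\begin{thm}\label{main2}
Let $Z$ be as in Theorem \ref{main}, with $H^1(Z,\OO_Z)=0$. Suppose that
$Z$ is not superspecial, or that $L^{2n}$ is prime to $p$.
\begin{enumerate}
\item $Z$ and a power of $L$ lift to a flat projective $W$-scheme whose
geometric generic fibre is a primitive symplectic variety.
\item The relation \eqref{fujiki} holds on $H^2_{\text{\rm\'et}}(Z,\QQ_l(1))$
for all $l\ne p$. If $Z$ is smooth, these quadratic spaces come from one
rational quadratic space of index $(3,b_2-3)$.
\end{enumerate}
\end{thm}

\head{Remark 2}
The models for Theorem \ref{main2} are the results of Deligne \cite{De}
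and Ogus \cite{Og} on K3 surfaces. Brantner and Taelman \cite{BT} lift
smooth varieties with trivial canonical bundle. They assume either
Hodge--de Rham degeneration and torsion-free crystalline cohomology, or
ordinarity and a condition on \'etale cohomology. The preprint \cite{CP}
also uses crystalline periods of forms to obtain lifting criteria, with
applications to symplectic varieties. Our construction of liftings is a
crystalline version of the period method of Kaledin and Verbitsky
\cite{KV}. The passage from periods to \eqref{fujiki} follows the argument
of Bogomolov and Huybrechts used in \cite[Lemma 2.4]{Ma}.

\begin{cor}\label{application}
Let $Z$ be as in Theorem \ref{main}, and let $f:Z\to B$ be a surjection
onto a normal projective variety with $0<\dim B<2n$. Then $\dim B=n$, the
Picard number of $B$ is one, and $\dim f(D)\ge n-1$ for every nonzero
effective Cartier divisor $D$.
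\end{cor}

\head{Remark 3}
In characteristic two, \eqref{fujiki} fails for a smooth symplectic
sixfold with $h^1(\OO)=0$ and $h^2(\OO)=1$, so \cite[Theorem 1.2]{Ma} does
not carry over word for word. It also fails for a fourfold which is
irreducible symplectic in the sense of Fu and Li \cite{FL}. We do not know
whether conditions (1) and (2) of Theorem \ref{main} alone imply
\eqref{fujiki}. Nor do we know whether Theorem \ref{main2} holds for
superspecial $Z$ when $p$ divides $L^{2n}$.

\medskip
Section 2 constructs formal liftings, and Section 3 contains the proofs of
the two theorems. The corollary and the examples are in Section 4.

\section{Periods of liftings}
In Sections 2 and 3, $Z$ is as in Theorem \ref{main}. There are two cases:
$$
 \text{(A) }\ \dim H^2(Z,\OO_Z)=1;\qquad
 \text{(B) }\ Z\text{ is smooth and }p\text{ is odd}.
$$

\para{2.1} Let $j:U\to Z$ be the inclusion. By condition (1) and
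\cite[III, VIII]{SGA}, we have $R^1j_*\OO_U=0$, and for $t\le2$ the
spaces $H^t(U,\Omega^s)$ are finite dimensional and
$H^t(Z,\OO_Z)=H^t(U,\OO_U)$. Hence $M$ is finitely generated, and it is
the limit of the finite length modules $H^2_{\rm cris}(U/W_m)$.

Let $U_m$ be a smooth lifting of $U$ to $W_m$, with a closed nondegenerate
$2$-form $\omega_m$. Its \emph{period} is the class of $\omega_m$ in
$H^2_{\rm dR}(U_m)=H^2_{\rm cris}(U/W_m)$. A \emph{formal lifting} $\UU$
is a compatible system $(U_m,\omega_m)_{m\ge1}$. Its period lies in $M$.

We use the following standard complex \cite[\S\S6--7]{BO}. Cover $U$ by
finitely many affine open sets $U_i$ with \'etale coordinates. Choose
$p$-adically complete smooth lifts $R_i$ of their rings, with lifts of
Frobenius. For $I=\{i_0<\dots<i_r\}$, let $D_I$ be the completed divided
power envelope of $U_I=\bigcap U_{i_s}$ in $\prod{\rm Spf}\,R_{i_s}$. Let
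$(C,\partial)$ be the total \v Cech complex of the $\Omega^\bullet_{D_I}$.
It is $p$-torsion free and complete, $\ph$ acts on it, and $C/p^m$
computes $H^*_{\rm cris}(U/W_m)$. We write $2$-cochains as
$a=(\zeta_i,\eta_{ij},f_{ijk})$, with components of form degree $2,1,0$.

Any lifting $U_m$ is glued from the ${\rm Spec}\,R_i/p^m$. Let $R_I$ be the
completed localization of $R_{i_0}$ along $U_I$. Then $D_I$ is a completed
divided power polynomial ring $R_I\langle\xi\rangle$. The variables
$\xi_c$ are the coordinates of the other factors minus lifts of their
images under the gluing. Give $\xi^{[\nu]}$ weight $|\nu|$, and give every
differential weight one.

Let $F^r\subset C$ be the divided power filtration defined by the kernels
of $D_I\to R_I/p^m$. Its image $\Phi^r$ in $C/p^m$ is the part of weight
$\ge r$. By the Poincar\'e lemma, setting $\xi=0$ maps $\Phi^r$
quasi-isomorphically to the \v Cech complex of $\Omega^{\ge r}_{U_m}$. Put
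$$
 C_m(e,e')=p^eC+p^{e'}F^1+F^2 .
$$
We only use the pairs $(m,0)$, $(m,m)$ and, if $(p,m)\ne(2,1)$, the pair
$(m+1,m)$. For these, $C_m(e,e')$ consists of the cochains whose parts of
weight $0$ and $1$ are divisible by $p^e$ and $p^{e'}$ respectively.
Finally put $N^1=C_1(1,0)$ and, for odd $p$, $N^2=C_1(2,1)$. Then
$\ph_r=\ph/p^r$ maps $N^r$ to $C$.

\para{2.2} Let $\kappa:M\to H^0(U,\Omega^2)$ be the map which reduces a
class modulo $p$, represents it locally by closed forms, and applies the
Cartier operator. Let $M^1$ be the sum of the torsion of $M$ and the
kernel of $M\to H^2(U,\OO)$. We recall some facts on the Nygaard
filtration.

\begin{lem}\label{nyg}
\begin{enumerate}
\item There is an operator $V$ on $M$ with $\ph V=V\ph=p^2$. The form
$\kappa(x)$ is closed and represents $Vx$ modulo $p$.
\item In $\bar M$ we have $V(\ker\kappa)=p\bar M^1$ and
$\ph(\bar M^1)\subset p\bar M$.
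\item For odd $p$, the map $\ph_2:H^2(N^2)\to M$ is bijective, and
$H^2(N^2/p^m)\to H^2(C/p^m)$ is injective. If $x=\ph_2[a]$, the $2$-forms
of $a$ reduce to $\kappa(x)$.
\end{enumerate}
\end{lem}

\head{Proof}
The truncated de Rham--Witt complex $W\OO\to W\Omega^1\to ZW\Omega^2$
computes $M$. Write $\mathsf F,\mathsf V$ for the operators of
$W\Omega^\bullet$. Closed forms lie in the image of the injective map
$\mathsf F$, which lifts the inverse Cartier operator \cite[I.3]{Il}. The
endomorphism $(p\mathsf V,\mathsf V,\mathsf F^{-1})$ proves (1).

On $U_I$, the Poincar\'e lemma lets us replace $D_I$ by $R_I$. There
$\ph_r$ factors as
$$
 N^r\longrightarrow(\Omega^\bullet_{R_I},pd)
 \longrightarrow(\Omega^\bullet_{R_I},d),
$$
the maps being $p^{s-r}$ and $\ph/p^s$ in degree $s$. The second is a
quasi-isomorphism by Cartier's theorem. The first is injective. Its
cokernel lies in degrees $>r$, and its cohomology in degree $r+1$ consists
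of the closed $(r+1)$-forms on $U_I$. For $r=2$ this gives (3). For $r=1$
it gives $\ker\kappa=\ph_1H^2(N^1)$. The image of $H^2(N^1)$ in $M$ is the
kernel of $M\to H^2(U,\OO)$, so (2) follows.
\qed

\medskip
By condition (3), $M^1\ne M$, and $\ker\kappa$ has colength one in $M$ and
contains the torsion. The submodule $M^1$ also has colength one. In case
(A) this is clear, and $M^1$ is the kernel of $M\to H^2(U,\OO)$.

If $Z$ is smooth, the pairing $\alpha\beta L^{2n-2}$ is nondegenerate by
the hard Lefschetz theorem (\cite{KM} and specialization). So $\det\ph$
and $\det V$ have valuation $b_2$. By Lemma \ref{nyg} (2), $M^1$ and
$\ker\kappa$ then have the same colength, which settles case (B). We also
see that if one of $\ph/p$ and $V/p$ is integral on $\bar M$, then it is
bijective. This is the assertion in Remark 1.

\para{2.3} We now lift one step at a time.

\begin{lem}\label{step}
Suppose $(p,m)\ne(2,1)$. Let $a\in C^2$, with $\partial a\in p^mC$,
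represent the period of $(U_m,\omega_m)$.
\begin{enumerate}
\item The cocycle $p^{-m}\partial a$ has zero image in $H^3(U,\OO)$.
\item Suppose $\partial a\in p^{m+1}C$. There is a class
$o\in H^2(U,\OO)$ with the following property. If $e\in C^2$ satisfies
$\partial e\in pC$ and maps to $-o$, then $(U_m,\omega_m)$ extends over
$W_{m+1}$ with period $a+p^me$. If $a\in C_m(m+1,m)$ and its $2$-forms
reduce to $\omega_m$, we can take $o=0$.
\end{enumerate}
\end{lem}

\head{Proof}
After adding a coboundary, $a$ lies in $C_m(m,m)$ and its $2$-forms reduce
to $\omega_m$. Dividing the part of weight $0$ by $p^m$ gives a chain map
$\rho$ from $C_m(m,m)$ to the \v Cech complex of $\OO_U$, with kernel
$C_m(m+1,m)$. The image of $p^{-m}\partial a$ is the coboundary of
$\rho(a)$. This proves (1).

For (2), put $o=[\rho(a)]$. Replacing $a$ by $a+p^me+p^m\partial b$ for a
suitable $b$, we may assume $a\in C_m(m+1,m)$. The gluings modulo
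$p^{m+1}$ over $U_{ij}$ which extend that of $U_m$ correspond to the
divided power maps
$$
 s_v:D_{ij}\to R_{ij}/p^{m+1},\qquad \xi_c\mapsto p^mv_c ,
$$
where $v=(v_c)$ is a vector field on $U_{ij}$. They kill $\xi^{[\nu]}$ for
$|\nu|\ge2$, $\xi^{[\nu]}d\xi_c$ for $|\nu|\ge1$, and $p^md\xi_c$. Let
$\theta_c\in\Omega^1_{R_{ij}}$ be the coefficient of $\xi_c$ in
$\eta_{ij}$. Compare the coefficients of $d\xi_c$ in
$d\eta_{ij}\equiv\pm(\zeta_j-\zeta_i)$ modulo $p$. We find that
$\pm\theta_c$ reduces to the contraction of $\omega_1$ with the $c$-th
coordinate field. Thus
\begin{equation}\label{glue}
 s_v^*\eta_{ij}=s_0^*\eta_{ij}\pm p^m\iota_v\omega_1 .
\end{equation}
The form $s_0^*\eta_{ij}$ is divisible by $p^m$ and $\omega_1$ is
nondegenerate. So exactly one gluing kills $\eta_{ij}$.

The gluings so chosen for $ij$ and $ik$ define a map
$D_{ijk}\to R_{ijk}/p^{m+1}$. It kills $f_{ijk}$, because
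$a\in C_m(m+1,m)$. Since
$\eta_{jk}-\eta_{ik}+\eta_{ij}\equiv\pm df_{ijk}$, it also kills
$\eta_{jk}$. By uniqueness, the gluings satisfy the cocycle condition and
define $U_{m+1}$. The image of $a$ in its \v Cech--de Rham complex is a
cocycle $(\zeta_i,0,0)$. This is the required closed form $\omega_{m+1}$.
\qed

\medskip
For $(p,m)=(2,1)$ the divided powers do not vanish, and \eqref{glue} is
no longer linear in $v$.

\begin{lem}\label{two}
Let $p=2$, $x\in M\setminus\ker\kappa$ and $\tau\in M\setminus M^1$. There
is a lifting $(U_2,\omega_2)$ with period $Vx+2t\tau$ for some $t\in W$.
\end{lem}

\head{Proof}
The form $\omega_1=\kappa(x)$ survives in the conjugate spectral sequence.
By \cite[Theorem 1.3]{AS}, the differential $d_2$ of that sequence is, up
to sign and Frobenius twist, contraction with the obstruction in
$H^2(U,T_U)$ to lifting $U$ over $W_2$. Since $\omega_1$ is nondegenerate,
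the obstruction vanishes. Fix a lifting of $U$, and represent $Vx$ by a
cocycle $a\in C_1(1,1)$ whose $2$-forms reduce to $\omega_1$.

Choose a vector space $Y$ of \v Cech cocycles which maps isomorphically
to $H^1(U,T_U)$. Reglue the lifting by $v\in Y$. The image of $a$ in the
new \v Cech--de Rham complex has the form $(\zeta_i,2\eta'_{ij},2f'_{ijk})$,
and $\Delta(v)=(\eta',f')$ is a $2$-cocycle of the complex
$\Omega_U^{\le1}$. The element $(2v)^{[\nu]}$, $\nu\ne0$, is always even.
It vanishes modulo $4$ unless $\nu$ has a single nonzero entry, equal to
some $2^s$, and then it is $2v_c^{2^s}$. So the computation of
\eqref{glue} gives
$$
 \Delta(v)=\Delta(0)\pm(\iota_v\omega_1,0)+Q(v),
$$
where $Q$ is a finite sum of $\sigma^s$-linear maps with $s\ge1$.

As $\tau$ spans $H^2(U,\OO)$, the space $H^1(U,\Omega^1)$ surjects onto
$H^2(U,\Omega^{\le1})/k\tau$. Hence $\Delta-\Delta(0)$ defines a
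homomorphism of vector groups $Y\to H^2(U,\Omega^{\le1})/k\tau$ with
surjective differential. It is therefore surjective on $k$-points. Choose
$v$ and $t$ with $[\Delta(v)]=-t\tau$. On the corresponding lifting,
$Vx+2t\tau$ is represented by a closed $2$-form which reduces to
$\omega_1$.
\qed

\para{2.4} In case (B), some classes of $H^2(U,\OO)$ may not come from
$M$. We control them with the length argument of Fontaine and Messing
\cite{FM}. It matters that only one extra level of lifting is needed.

\begin{lem}\label{fm}
Let $p$ be odd, and let $U_{m+1}$ be a lifting with reduction $U_m$. Then
$H^2(C/p^m)\to H^2(U_m,\OO)$ is surjective.
\end{lem}

\head{Proof}
The complexes $\Phi^0,\Phi^1,\Phi^2\subset C/p^m$ are the images of $C$,
$C_{m+1}(m+1,0)$ and $C_{m+1}(m+2,m+1)$. Using representatives in these
three complexes, we obtain a sequence
$$
 0\to\Phi^1\oplus\Phi^2\xrightarrow{u}\Phi^0\oplus\Phi^1\oplus\Phi^2
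 \to N^2/p^mN^2\to0 .
$$
Here $u(a,b)=(a,b-pa,-pb)$, and the second map is
$(c_0,c_1,c_2)\mapsto p^2c_0+pc_1+c_2$. One checks separately in weights
$0$, $1$ and $\ge2$ that it is well defined and exact.

The cokernel of $H^2(u)$ has length at least that of $H^2(\Phi^0)$. It
embeds in $H^2(N^2/p^m)$, whose length is at most that of $H^2(\Phi^0)$ by
Lemma \ref{nyg} (3). So this embedding is onto, and $H^3(u)$ is injective.
If $H^3(\Phi^1)\to H^3(\Phi^0)$ had a kernel, it would contain a nonzero
$a$ with $pa=0$, and $(a,0)$ would be killed by $H^3(u)$. So this map is
injective, which is the assertion.
\qed

\begin{prop}\label{lift}
Let $x\in M\setminus\ker\kappa$ and $\tau\in M\setminus M^1$. There is a
formal lifting whose period in $\bar M$ is $Vx+pt\tau$ for some $t\in W$.
For every formal lifting, $H^2(\UU,\OO)$ has rank at most one.
\end{prop}

\head{Proof}
In case (A), start from $(U,\kappa(x))$, or from Lemma \ref{two} if $p=2$.
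Apply Lemma \ref{step} (2) repeatedly, taking for $e$ a multiple of a
cocycle which represents $\tau$. The module $H^2(\UU,\OO)$ is cyclic.

Consider case (B). By Lemma \ref{nyg} (3), $x=\ph_2[a_0]$ for a cocycle
$a_0\in N^2$, and $[a_0]=Vx$ in $\bar M$. Lemma \ref{step} gives
$(U_2,\omega_2)$ with period $a_0$. Let $G_s$ be the image of $H^2(C/p^s)$
in $H^2(U,\OO)$. Then $G_1=H^2(U,\OO)$ by Lemma \ref{fm}, and
$G_\infty=\bigcap G_s$ is the image of $M$. Choose cochains $e_i\in C^2$
and levels $1\le s_i\le\infty$ as follows. Those of level $s<\infty$
satisfy $\partial e_i=p^{s}w_i$ and give a basis of $G_s/G_{s+1}$. Those
of level $\infty$ are cocycles giving a basis of $G_\infty$. Since $M^1$
has colength one, we can take the latter to represent $\tau$ and torsion
classes.

We claim that if a lifting $U_m$ exists, then the $w_i$ with $s_i\le m-2$
have independent images in $H^3(U,\OO)$. Suppose that a nonempty sum
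$\sum c_iw_i$ with unit coefficients maps to zero. Let $s$ be the largest
level in the sum, and put $y=\sum c_ip^{s-s_i}e_i$. Then
$\partial y=p^s\sum c_iw_i$. So the image of $y$ in the \v Cech complex of
$\OO_{U_{s+1}}$ becomes a cocycle after a change by a multiple of $p^s$.
By Lemma \ref{fm}, the class of $y$ in $H^2(U,\OO)$ lies in $G_{s+1}$.
This contradicts the choice of the $e_i$ of level $s$, and proves the
claim.

Now let $m\ge2$, and suppose that the period of $(U_m,\omega_m)$ is
represented by $a=a_0+p^2\sum t_ie_i$. Then
$$
 \partial a=\sum_{s_i<\infty}p^{2+s_i}t_iw_i\in p^mC .
$$
The terms with $s_i\ge m-1$ are divisible by $p^{m+1}$. By the claim, the
other coefficients are divisible by $p^m$. By the claim and Lemma
\ref{step} (1), they are divisible by $p^{m+1}$. So Lemma \ref{step} (2)
applies, with $e$ a combination of the $e_i$. In the limit $a$ is a
cocycle, and the claim forces $t_i=0$ for $s_i<\infty$. This gives the
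formal lifting.

For any formal lifting, $M\to H^2(\UU,\OO)$ is surjective by Lemma
\ref{fm}, and $H^2(\UU,\OO)/p$ embeds in $H^2(U,\OO)$. So $H^2(\UU,\OO)$
is generated by $\tau$ and torsion classes.
\qed

\para{2.5} The next lemma will take the place of complex conjugation.

\begin{lem}\label{div}
Let $\alpha$ be the period of a formal lifting. If $p=2$, assume that
$\kappa(\alpha)=0$ and that Frobenius is zero on $H^2(U,\OO)$. Then
$\ph(\alpha)\in p^2M$.
\end{lem}

\head{Proof}
Take the $\xi_c$ defined by the gluing of the formal lifting. Represent
$\alpha$ by a cocycle $a$ of weight $\ge2$. If $p$ is odd, then $a\in N^2$
and we are done.

Let $p=2$. For $h$ in the ideal $(\xi)$ of $R_I[[\xi]]$, write
$\ph(h)=h^2+2\delta(h)$, and let $\gamma(h)$ be the image of $\delta(h)$
in $\OO_U$. Thus $\ph_1(h)=h^{[2]}+\delta(h)$. Define an $R_I$-linear map
$\epsilon:D_I\to\OO(U_I)$ by
$$
 \epsilon(1)=1,\qquad
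 \epsilon\bigl(\xi_c^{[2^s]}\bigr)=\gamma(\xi_c)^{2^{s-1}}\quad(s\ge1),
$$
and by zero on the other monomials. It kills the $\xi_cD_I$ and all
products of two elements of positive weight. The map $\gamma$ is additive
and $\gamma(rh)=r^2\gamma(h)$. Hence the displayed formula holds with any
$h\in(\xi)$ in place of $\xi_c$. So $\epsilon$ commutes with the \v Cech
maps. Extended by zero on forms of positive degree, it is a chain map from
$C$ to the \v Cech complex of $\OO_U$.

For $|\nu|\ge2$ we have
$\ph_1(\xi^{[\nu]})=(2^{|\nu|-1}/\nu!)\prod\ph_1(\xi_c)^{\nu_c}$. This is
even unless $\xi^{[\nu]}=\xi_c^{[2^s]}$, in which case it is
$\delta(\xi_c)^{2^s}$ modulo $2$. Therefore
\begin{equation}\label{square}
 \ph_1(g)\equiv\epsilon(g)^2\pmod 2
 \qquad\text{for }g\in D_I\text{ of weight}\ge2 .
\end{equation}
Here we use that squaring is a well defined map $\OO(U_I)\to D_I/2$. It
gives a chain map from the \v Cech complex of $\OO_U$ to $C/2$.

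For $r\in R_I$ we also have $\epsilon\ph_1(2r)=r^2$ and
$\epsilon\ph_1(r\xi_c)=2r^2\gamma(\xi_c)=0$. With \eqref{square}, this
shows that $\epsilon\ph_1$ maps $N^1$ to cochains whose entries are
squares. Since $\kappa(\alpha)=0$, the class $\alpha$ lies in
$\ph_1H^2(N^1)$. So $[\epsilon(a)]$ lies in the image of Frobenius on
$H^2(U,\OO)$, and is zero. On the components of $a$ of positive form
degree, $\ph$ is divisible by $4$. By \eqref{square}, $\ph_1(a)$ is thus a
coboundary modulo $2$, and $\ph(\alpha)\in4M$.
\qed

\section{Proof of Theorems \ref{main} and \ref{main2}}
\noindent
(3.1) Let $\Lambda\subset M$ be the inverse image of a $\ph$-stable
subspace of $M\otimes K$. Put
$$
 \Lambda^\ph=\{y\in\bL\mid\ph y\in p\bL\},\qquad
 \Lambda^V=\{y\in\bL\mid Vy\in p\bL\}.
$$
Call $\Lambda$ \emph{admissible} if both differ from $\bL$. By (2.2), they
are then the images of $\Lambda\cap M^1$ and $\Lambda\cap\ker\kappa$, and
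they have colength one. Let $\PP(\Lambda)$ be the set of periods of formal
liftings which lie in $\bL$.

Say that a surjection $\lambda:\bL\to W$ has \emph{slope one} if
$\lambda\ph=pu\,\sigma\lambda$ for a unit $u$. The map $V/p$ is a bijection
$\Lambda^V\to\Lambda^\ph$, and it preserves the valuation of such a
$\lambda$. So for admissible $\Lambda$,
\begin{equation}\label{special}
 \ker\lambda\subset\Lambda^\ph\ \text{ or }\ \ker\lambda\subset\Lambda^V
 \quad\Longrightarrow\quad
 \Lambda^\ph=\Lambda^V=\lambda^{-1}(pW).
\end{equation}

\begin{lem}\label{hyperplane}
Let $\Lambda$ be admissible and let $\lambda$ have slope one. Then
$\PP(\Lambda)\setminus\ker\lambda$ is not contained in a Zariski closed
subset of $\Lambda\otimes K$ of codimension $\ge2$.
\end{lem}

\head{Proof}
Suppose that $\Sigma$ is such a subset, and let
$\tau\in\bL\setminus\Lambda^\ph$. The set $\Sigma+K\tau$ is not Zariski
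dense, while $V(\bL\setminus\Lambda^V)$ is. So for general
$x\in\bL\setminus\Lambda^V$, the period $\alpha=Vx+pt\tau$ given by
Proposition \ref{lift} lies in $\ker\lambda$. This forces
$\lambda(\tau)\ne0$. Thus $\ker\lambda\subset\Lambda^\ph$, and
\eqref{special} applies.

It follows that $\kappa(\alpha)=0$ and $\ph\tau\in\Lambda^\ph$. In case
(A), the latter says that Frobenius is zero on $H^2(U,\OO)$. By Lemma
\ref{div}, $\alpha=Vz$ for some $z\in\bL$. Then $\lambda(z)=0$, so
$z\in\Lambda^V$ and $\alpha\in p\bL$. This contradicts $Vx\notin p\bL$.
\qed

\para{3.2} We next relate periods on $U$ to intersection numbers on $Z$.

\begin{lem}\label{vanish}
Suppose that $\alpha\in H^2(Z)$ restricts to the period of a formal
lifting $\UU$.
\begin{enumerate}
\item $\alpha^{n+1}\beta=0$ for all $\beta\in H^{2n-2}(Z)$.
\item If $\beta\in H^2(Z)$ has zero image in $H^2(\UU,\OO)\otimes K$, then
$\alpha^n\beta^n=0$.
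\end{enumerate}
\end{lem}

\head{Proof}
As $R^1j_*\OO_U=0$, the sheaves $j_*\OO_{U_m}$ define compatible flat
liftings $Z_m$ of $Z$. Put $A_m^\bullet=j_*\Omega^\bullet_{U_m}$. The
natural maps from rigid to crystalline cohomology \cite[1.9]{Be2}, and
from there to the de Rham cohomology of $Z_m$, give a ring homomorphism
$$
 r:H^*(Z)\longrightarrow
 \bigl(\varprojlim H^*(Z,A_m^\bullet)\bigr)\otimes K .
$$

We show that $r$ is injective on $H^{4n}(Z)$, the line spanned by
$L^{2n}$. The sheaf $A_m^{2n}$ is the dualizing sheaf of $Z_m$, so there
is a trace $H^{2n}(Z,A^{2n}_m)\to W_m$. On classes supported at a point
$z\in U$ it is the residue. By Lichtenbaum's theorem, $H^{2n}$ of a
quasi-coherent sheaf on $Z_m\setminus\{z\}$ vanishes. Hence every class in
$H^{2n}(Z,A_m^{2n-1})$ comes from one supported at $z$. Exact forms have
no residue, so the trace descends to $H^{4n}(Z,A^\bullet_m)$. Replace $L$
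by a very ample multiple, and choose a linear subspace of codimension $2n$
which meets $Z$ transversally at points of $U$. Its crystalline class with
supports pulls back to the sum of the classes of these points
\cite[VI]{Be1}. So the trace of $r(L^{2n})$ is, up to sign, the degree of
$Z$, and is nonzero.

The cone of $A^\bullet_m\to Rj_*\Omega^\bullet_{U_m}$ lies in degrees
$\ge2$, because $R^1j_*\OO_{U_m}=0$. So $H^2(Z,A^\bullet_m)$ embeds in
$H^2_{\rm dR}(U_m)$, and $r(\alpha)$ is the system of classes
$[\omega_m]$. Now (1) follows from $\omega_m^{n+1}=0$. For (2), note that
$H^2(Z_m,\OO)$ embeds in $H^2(U_m,\OO)$. So a fixed multiple of $r(\beta)$
comes from $H^2(Z,A_m^{\ge1})$ for every $m$, and $\omega_m^n$ annihilates
$A_m^{\ge1}$.
\qed

\para{3.3} {\scshape Proof of Theorem \ref{main}.\quad}
Put $\Lambda=\Lambda_Z$, so that $H^2(Z)$ surjects onto
$\Lambda\otimes K$. The polynomial $T(\alpha)=\alpha^{2n}$ on $H^2(Z)$ is
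nonzero at $L$, and $T(\ph\alpha)=p^{2n}\sigma T(\alpha)$. Let $\Sigma$ be
the Zariski closure of $\bigcup_{i\in{\mathbb Z}}\ph^i\PP(\Lambda)$ in
$\Lambda\otimes K$. By Lemma \ref{vanish} (1), $T$ and its derivatives of
order $<n$ vanish on the inverse image of $\Sigma$. By Proposition
\ref{lift}, $\Sigma$ has dense image in $(\Lambda\otimes K)/K\tau$ for
$\tau\in\bL\setminus\Lambda^\ph$. So $\Sigma$ has codimension one.

Let $g$ be a reduced equation of the union of its components of
codimension one, viewed as a polynomial on $H^2(Z)$. Then $g^n$ divides
$T$, so $\deg g\le2$. If $g$ were linear, its kernel would be
$\ph$-stable. Since $g(L)\ne0$ and $\ph L=pL$, a multiple of $g$ would
have slope one, contrary to Lemma \ref{hyperplane}. Hence $g$ is
quadratic, and $T=L^{2n}g^n$ once we normalize $g(L)=1$. The terms of
degree one and two in $s$ of $T(L+s\alpha)$ give $g=q_Z$. This proves
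\eqref{fujiki}. They also give, for the associated bilinear form,
$$
 q_Z(\alpha,L)=\alpha L^{2n-1}/L^{2n}.
$$

Let $Z$ be smooth. The radical of $q_Z$ lies in the kernel of the pairing
$\alpha\beta L^{2n-2}$, so it is zero by the hard Lefschetz theorem. The
odd Todd classes vanish because $T_Z$ is self-dual. On any formal lifting,
${\rm td}_{2i}$ lies in step $2i$ of the Hodge filtration. Hence
${\rm td}_{2i}\,\alpha^{n-i+1}=0$ for every period $\alpha$. The
polynomial ${\rm td}_{2i}\,\beta^{2n-2i}$ in $\beta$ therefore vanishes to
order $n-i$ at the periods, and at their translates by $\ph$. So it is a
constant multiple of $q_Z^{n-i}$. Riemann--Roch gives the assertion on
$\chi(D)$.
\qed

\para{3.4} {\scshape Proof of Theorem \ref{main2}.\quad}
By (3.3), $q_Z$ is defined on $\Lambda_Z\otimes K$, and
$q_Z(\ph\alpha)=p^2\sigma q_Z(\alpha)$. Let $\Lambda\subset\Lambda_Z$ be
the orthogonal complement of $L$. We first check that it is admissible. If
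$Z$ is not superspecial, apply \eqref{special} to $\Lambda_Z$ and a
multiple of $q_Z(\cdot,L)$. Suppose instead that $p\nmid L^{2n}$. The
numbers $\alpha L^{2n-1}$ lie in $W$ for $\alpha\in\Lambda_Z$, as one sees
on a smooth curve in $U$ cut out by a multiple of $L$ prime to $p$. So
$\bL_Z=WL\oplus\bL$, and admissibility follows from $\ph L=VL=pL$.

Let $R\subset\Lambda\otimes K$ be the radical of $q_Z$. We claim that
$\PP(\Lambda)\not\subset R$. Take $\tau\in\bL\setminus\Lambda^\ph$.
Periods are isotropic, so $\tau\notin R$: otherwise Proposition \ref{lift}
would give $q_Z(Vx)=0$ for a Zariski dense set of $x\in\Lambda_Z$. If
$\PP(\Lambda)\subset R$, the same proposition gives
$\Lambda\otimes K=R\oplus K\tau$. Then $q_Z$ is a nonzero multiple of
$\lambda^2$ on $\bL$, where $\lambda$ has slope one and kills all of
$\PP(\Lambda)$. This contradicts Lemma \ref{hyperplane}.

Choose a formal lifting $\UU$ with period in $\PP(\Lambda)\setminus R$,
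and let $\alpha\in H^2(Z)$ restrict to this period. Let $H_0$ be the
kernel of $H^2(Z)\to H^2(\UU,\OO)\otimes K$. It has codimension at most
one, by Proposition \ref{lift}. As $q_Z(\alpha)=0$, the relation
\eqref{fujiki} shows that $\alpha^n\beta^n$ is a nonzero constant times
$q_Z(\alpha,\beta)^n$. By Lemma \ref{vanish} (2), $H_0$ lies in the
hyperplane $\alpha^\perp$. Hence $H_0=\alpha^\perp$, and $L\in H_0$.

We lift a power of $L$ as in \cite[Theorem 3.8]{BO2}. Let $\mathfrak Z$ be
the formal scheme $(Z_m)$, and lift transition functions of $L$ to units
$g_{ij}$ on $\mathfrak Z$. The image of the crystalline class of $L$ in
$H^2(\mathfrak Z,\OO)\subset H^2(\UU,\OO)$ is represented by
$\pm\log(g_{ij}g_{jk}g_{ik}^{-1})$. It is torsion, so
$p^N\log(g_{ij}g_{jk}g_{ik}^{-1})$ is the coboundary of some $(h_{ij})$.
Then $g_{ij}^{p^{N+2}}\exp(-p^2h_{ij})$ is a cocycle, and $L^{p^{N+2}}$
lifts. By Grothendieck's existence theorem, $\mathfrak Z$ comes from a
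flat projective $W$-scheme $\mathcal Z$.

The inverses of the $\omega_m$ give compatible maps
$\Omega^2_{Z_m}\to\OO_{Z_m}$, and these algebraize as well. The resulting
bivector is nondegenerate on a smooth open subset of $\mathcal Z$
containing $U$. So the geometric generic fibre $Z'$ is Cohen--Macaulay, and
outside codimension four it is smooth with a nondegenerate $2$-form. It is
therefore normal, and the form extends to a resolution by Flenner's
theorem \cite{Fl}. Such singularities are rational \cite{Bea}, so the
space of $2$-forms has dimension $h^2(\OO_{Z'})$. Semicontinuity of
$h^1(\OO)$, and of $h^2(\OO)$ in case (A) or $h^0(\Omega^2)$ in case (B),
shows that $Z'$ is primitive. This proves (1).

By \cite[Theorem 2]{Sc} and the Lefschetz principle, $Z'$ satisfies
\eqref{fujiki}, and the form on the rational cohomology of a complex model
has index $(3,b_2(Z')-3)$. The specialization map
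$H^*_{\text{\'et}}(Z,\QQ_l)\to H^*_{\text{\'et}}(Z',\QQ_l)$ preserves
products, the class of $L$ and degrees. It is bijective if $Z$ is smooth.
This proves (2).
\qed

\section{Fibre space structure}
\noindent
(4.1) {\scshape Proof of Corollary \ref{application}.\quad}
Given \eqref{fujiki}, the numerical arguments of \cite[Section 3]{Ma}
apply. Let $h$ be the pull-back of an ample divisor on $B$.

\head{Step 1}
We have $h^{2n}=0$, so $q_Z(h)=0$. Also $c=q_Z(h,L)>0$. Hence
$(L+sh)^{2n}=L^{2n}(1+2cs)^n$. The degree of the left side in $s$ is
$\dim B$, so $\dim B=n$.

\head{Step 2}
Let $E$ be a Cartier divisor on $B$, and choose $s\in\QQ$ such that
$y=f^*E-sh$ satisfies $yL^{2n-1}=0$. Since $y^{2n}=0$, we get $q_Z(y)=0$,
and so $y^2L^{2n-2}=0$. By the Hodge index theorem, $y$ is numerically
trivial. Thus $\rho(B)=1$.

\head{Step 3}
Differentiating \eqref{fujiki} gives
$$
 D\,(L+sh)^{2n-1}=L^{2n}\,q_Z(D,L+sh)\,(1+2cs)^{n-1}.
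$$
The left side is a nonzero polynomial in $s$ of degree $\dim f(D)$. So
$\dim f(D)\ge n-1$.
\qed

\para{4.2} We give the examples of Remark 3. The fourfold below is the
characteristic two analogue of the Calabi--Yau cover studied in
\cite{OS,Ha}. Srivastava \cite{Sr} found other pathologies of symplectic
varieties by using supersingular Enriques surfaces.

\head{Example}
Let $p=2$, and let $E=S/\iota$ be an Enriques surface with an \'etale K3
cover $S$. Its canonical bundle is trivial \cite{BM}. The Hilbert scheme
$E^{[2]}$ is symplectic: take the trace of a generator $f\,dx\wedge dy$
from the universal family. Nondegeneracy is clear at reduced subschemes.
Near the others there are \'etale coordinates $s,t,a,b$ in which the
universal ideal is $(x^2-sx+t,\ y-a-bx)$, and the form is
$$
 {\rm Tr}\ \frac{f\,(x\,ds-dt)\wedge(da+x\,db)}{2x-s}.
$$
By Euler's formula for the trace, it is regular and its Pfaffian is, up to
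sign, the norm of the unit $f$.

Let $\Gamma$ be the group of order four generated by the involutions
$(u,v)\mapsto(v,u)$ and $(u,v)\mapsto(\iota v,\iota u)$ of $S\times S$. It
has index two in the dihedral group whose quotient is ${\rm Sym}^2E$, and
the other four elements have no fixed points. So
$(S\times S)/\Gamma\to{\rm Sym}^2E$ is an \'etale double cover. Its
pull-back $X\to E^{[2]}$ is a smooth projective symplectic fourfold. We
have $X=Y/\Gamma$, where $Y$ is the blow-up of $S\times S$ along the
diagonal and the graph of $\iota$.

The variety $Y$ is simply connected and $\Gamma$ is generated by elements
with fixed points. Hence $X$ is simply connected. Since
$H^0(S,\Omega^1)=0$ \cite{RS}, the $\Gamma$-invariant $2$-forms on
$S\times S$ form a line, and $h^0(X,\Omega^2)=1$. The form is closed, so
$X$ is irreducible symplectic in the sense of \cite{FL}.

The two exceptional divisors $D_1,D_2$ on $X$ are disjoint, and
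$\rho(X)\ge3$. Suppose that $y^4$ were a multiple of the square of a
quadratic form on divisor classes. As in (3.3), this form would be
proportional to $q_X$, which is nondegenerate by the Hodge index theorem.
From $D_1D_2y^2=0$ we would get
$$
 q_X(D_1,D_2)\,q_X(y)+2\,q_X(D_1,y)\,q_X(D_2,y)=0
$$
for all $y$. Taking $y=L$ shows that $q_X(D_1,D_2)\ne0$. Then $q_X$ has
rank at most two, a contradiction. So $X$ satisfies no Fujiki relation.

An $\OO_X$-torsor has a section $w$ on $Y$, because $H^1(Y,\OO_Y)=0$. For
each of the two generators $\gamma$ of $\Gamma$, the constant
$\gamma w-w$ vanishes at a fixed point. So $w$ descends, and
$H^1(X,\OO_X)=0$. The surface $E$ lifts to characteristic zero \cite{Li},
so $\chi(\OO_{E^{[2]}})=1$ and $\chi(\OO_X)=2$. Serre duality now gives
$H^2(X,\OO_X)=0$.

Finally, let $S'$ be an ordinary K3 surface. The sixfold $S'\times X$ is
smooth and symplectic, with $h^1(\OO)=0$ and $h^2(\OO)=1$. It satisfies
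every condition of Theorem \ref{main} except $h^0(\Omega^2)=1$. It maps
onto a surface, so by Step 1 it satisfies no Fujiki relation.

\begin{thebibliography}{99}
\bibitem{AS} P.~Achinger and J.~Suh, Some refinements of the
Deligne--Illusie theorem, Algebra Number Theory 17 (2023).
\bibitem{BL} B.~Bakker and C.~Lehn, The global moduli theory of symplectic
varieties, J. Reine Angew. Math. 790 (2022).
\bibitem{Bea} A.~Beauville, Symplectic singularities, Invent. Math. 139
(2000).
\bibitem{Be1} P.~Berthelot, Cohomologie cristalline des sch\'emas de
caract\'eristique $p>0$, Lecture Notes in Math. 407, 1974.
\bibitem{Be2} P.~Berthelot, Finitude et puret\'e cohomologique en
cohomologie rigide, Invent. Math. 128 (1997).
\bibitem{BO} P.~Berthelot and A.~Ogus, Notes on crystalline cohomology,
Princeton Univ. Press, 1978.
\bibitem{BO2} P.~Berthelot and A.~Ogus, $F$-isocrystals and de Rham
cohomology I, Invent. Math. 72 (1983).
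\bibitem{CP} Bogomolov--Tian--Todorov theorems via crystalline periods of
differential forms, preprint, arXiv:2612.50199.
\bibitem{BM} E.~Bombieri and D.~Mumford, Enriques' classification of
surfaces in char. $p$, III, Invent. Math. 35 (1976).
\bibitem{BT} L.~Brantner and L.~Taelman, Deformations and lifts of
Calabi--Yau varieties in characteristic $p$, arXiv:2407.09256.
\bibitem{De} P.~Deligne, Rel\`evement des surfaces K3 en caract\'eristique
nulle, Lecture Notes in Math. 868, 1981.
\bibitem{Fl} H.~Flenner, Extendability of differential forms on
non-isolated singularities, Invent. Math. 94 (1988).
\bibitem{FM} J.-M.~Fontaine and W.~Messing, $p$-adic periods and $p$-adic
\'etale cohomology, Contemp. Math. 67 (1987).
\bibitem{FHL} L.~Fu, X.~Huang and Z.~Li, Supersingular Tate conjecture for
irreducible symplectic varieties of known types: I, arXiv:2609.38801.
\bibitem{FL} L.~Fu and Z.~Li, Supersingular irreducible symplectic
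varieties, arXiv:1808.05851.
\bibitem{Fu} A.~Fujiki, On the de Rham cohomology group of a compact
K\"ahler symplectic manifold, Adv. Stud. Pure Math. 10 (1987).
\bibitem{SGA} A.~Grothendieck, Cohomologie locale des faisceaux
coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2),
North-Holland, 1968.
\bibitem{Ha} T.~Hayashi, Universal covering Calabi--Yau manifolds of the
Hilbert schemes of $n$ points of Enriques surfaces, arXiv:1502.02231.
\bibitem{Il} L.~Illusie, Complexe de de Rham--Witt et cohomologie
cristalline, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{KV} D.~Kaledin and M.~Verbitsky, Period map for non-compact
holomorphically symplectic manifolds, Geom. Funct. Anal. 12 (2002).
\bibitem{KM} N.~Katz and W.~Messing, Some consequences of the Riemann
hypothesis for varieties over finite fields, Invent. Math. 23 (1974).
\bibitem{Ki} T.~Kirschner, Irreducible symplectic complex spaces,
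arXiv:1210.4197.
\bibitem{Li} C.~Liedtke, Arithmetic moduli and lifting of Enriques
surfaces, J. Reine Angew. Math. 706 (2015).
\bibitem{Ma} D.~Matsushita, Fujiki relation on symplectic varieties,
arXiv:math/0109165.
\bibitem{OS} K.~Oguiso and S.~Schr\"oer, Enriques manifolds,
arXiv:1001.4912.
\bibitem{Og} A.~Ogus, Supersingular K3 crystals, Ast\'erisque 64 (1979).
\bibitem{RS} A.~Rudakov and I.~Shafarevich, Inseparable morphisms of
algebraic surfaces, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976).
\bibitem{Sc} M.~Schwald, Fujiki relations and fibrations of irreducible
symplectic varieties, arXiv:1701.09069.
\bibitem{Sr} T.~K.~Srivastava, Pathologies of Hilbert scheme of points of
supersingular Enriques surface, arXiv:2010.08976.
\bibitem{Ya} Z.~Yang, On irreducible symplectic varieties of
${\rm K3}^{[n]}$-type in positive characteristic, arXiv:1911.05653.
\bibitem{Zo} H.~Zou, Quasi-$F$-split primitive symplectic varieties in
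positive characteristic, arXiv:2609.35467.
\end{thebibliography}

\end{document}
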